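\documentclass[11pt,letterpaper]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\OPT}{\mathrm{OPT}}

\title{The Optimal Competitive Ratio of\\ Fractional Fully Online Matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{titlepage}
\maketitle
\thispagestyle{empty}
\begin{abstract}
In fully online matching, introduced by Huang et al.\ (STOC 2018), every vertex of a graph arrives online and can be matched until its deadline. Water-filling is an optimal fractional algorithm when only one side of a bipartite graph is online, but Huang, Tang, Wu, and Zhang (FOCS 2020) showed that it is not optimal in the fully online model. The optimal ratio has remained unknown, with the best bounds at about $0.6$ and $0.6132$.

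We determine the optimal competitive ratio of fractional fully online matching. It equals a constant $\Gamma^*$ defined by an explicit variational problem over one monotone function on $[0,1]$, and $0.605\le\Gamma^*<0.607$. There is a deterministic $\Gamma^*$-competitive algorithm on general graphs, and no randomized algorithm does better even on bipartite graphs. Both proofs treat the price of a vertex as a martingale. The algorithm comes from the minimax theorem, and its analysis assigns each vertex a gain that depends on the whole trajectory of its price. The hard instances contain one vertex for every way of driving a random walk by a common sequence of coins.
\end{abstract}
\end{titlepage}

\section{Introduction}

Karp, Vazirani, and Vazirani~\cite{KVV} introduced online bipartite matching, in which one side of the graph is given in advance and each vertex of the other side must be matched when it arrives. Their Ranking algorithm has the optimal competitive ratio $1-\frac1e$. In the fractional version of the problem the same optimal ratio is attained by the deterministic Water-filling algorithm~\cite{KP}.

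\paragraph{Fully Online Matching.}
In markets such as ride-hailing, no participant is known in advance, and each of them waits only for a while. The fully online model of Huang et al.~\cite{HKT} therefore gives every vertex an arrival and a deadline, and allows general graphs. Water-filling is exactly $2-\sqrt2\approx0.586$-competitive in this model~\cite{HPT}.

Huang, Tang, Wu, and Zhang~\cite{HTWZ} observed that Water-filling ignores the edges between vertices that are still waiting. Their Eager Water-filling algorithm uses these edges and is $0.592$-competitive. Tang and Zhang~\cite{TZ} let the price of a vertex depend on its history and obtained $0.6$, which is stated as $0.599$ in the recent full version~\cite{HTWZ26}. Meanwhile the upper bound went from $0.6317$~\cite{HKT} to $0.6297$~\cite{EKLS}, and then to $0.6132$~\cite{TZ,HTWZ26}. A difficulty in closing the gap is that the state of the game includes an arbitrary graph on the waiting vertices. It cannot be summarized by their water levels.

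\subsection{Our Contributions}

We answer the question left by this line of work: \emph{what is the optimal competitive ratio of fractional fully online matching?} The answer is expressed in terms of a single one-dimensional Brownian motion.

\paragraph{The Optimal Ratio.}
Fix $\Gamma\in[\frac12,1)$, and let $\gamma=1-\Gamma$ and $f_0(x)=(x-\gamma)^+$. A function $f:[0,1]\to[0,\Gamma]$ is \emph{admissible} if it is nondecreasing, $f\ge f_0$, and $f=f_0$ on $[0,\frac12)$. It defines a concave function $h$ and a convex function $g$ by
\begin{equation}\label{eq:hg}
h(x)=x\Big(\Gamma+\int_x^1\frac{f(m)}{m^2}\dd m\Big),\qquad g(x)=\Gamma-h(1-x).
\end{equation}
Let $\E_\tau$ denote expectation over a Brownian motion $B_t$ that starts at $\tau\in[0,1]$ and is absorbed at $0$ and $1$. Let $M$ be its overall maximum, let $L_t$ be its minimum up to time $t$, and let
\[
S_g=\sup_{t\ge0}\big\{g(L_t)+g'(L_t)(B_t-L_t)\big\}.
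\]

\begin{definition}[Optimal Ratio]
A ratio $\Gamma$ is \emph{feasible} if some admissible $f$ satisfies
\begin{equation}\label{eq:main}
\forall\tau\in[0,1]:\qquad \E_\tau\big[\max\{f(M),S_g\}\big]\le\tau .
\end{equation}
Let $\Gamma^*$ be the supremum of the feasible ratios.
\end{definition}

The left-hand side of Eqn.~\eqref{eq:main} is convex in $f$. It is an explicit one-dimensional integral, given in Eqn.~\eqref{eq:C}. We do not know a closed form for $\Gamma^*$. Appendix~\ref{sec:numerics} locates it within $0.001$ of $0.606$ by calculations that need only a pocket calculator.

\paragraph{An Optimal Algorithm.}
By the minimax theorem we may assume that the instance is drawn from a known distribution. The best online algorithm then solves a linear program. Its dual gives every vertex a price that evolves as a martingale, and the prices of two neighbors sum to at least $1$ for as long as both are present. The value of the algorithm is at least the expected sum of the prices at arrival.

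We reveal the instance gradually, so that each price becomes a time-changed Brownian motion. We then give every vertex a gain that depends only on its own price trajectory, and whose expectation is at most its price at arrival. Suppose that $u$ arrives and leaves before its neighbor $v$. Whenever the price of $v$ drops to $b$ while $u$ is present, the price of $u$ rises to at least $1-b$. Hence $u$ collects more and $v$ can be given less. The term $f(M)$ in Eqn.~\eqref{eq:main} pays for the role of $u$, and $S_g$ pays for the role of $v$. See Section~\ref{sec:algorithm}.

\begin{theorem}\label{thm:algorithm}
There is a deterministic $\Gamma^*$-competitive algorithm for fractional fully online matching on general graphs. Moreover, $\Gamma^*\ge0.605$.
\end{theorem}

This is an information-theoretic result. Given a bound on the number of vertices, the algorithm is the solution of a finite linear program of exponential size. We do not give a polynomial-time implementation.

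\paragraph{A Matching Hardness Result.}
The adversary has to announce an edge before it knows how the two prices will move, whereas the optimal matching is chosen in hindsight. We show that this restriction costs the adversary nothing. Our instances let the optimal matching pair up any two random-walk trajectories whose sum stays slightly above $1$. Any competitive algorithm thus yields gains on trajectories, from which we extract a solution of Eqn.~\eqref{eq:main}. See Section~\ref{sec:hardness}.

\begin{theorem}\label{thm:hardness}
No randomized algorithm for fractional fully online matching has a competitive ratio larger than $\Gamma^*$, even on bipartite graphs. Moreover, $\Gamma^*<0.607$.
\end{theorem}

The upper bound also applies to randomized integral algorithms.

\subsection{Other Related Works}

The optimal fractional ratios of two neighboring models are known. For general vertex arrival, the ratio $0.526$ of Wang and Wong~\cite{WW} was shown to be tight by Tang~\cite{Tang}. For edge arrival, the ratio is $\frac12$~\cite{GKMSW}, even with preemption~\cite{AJX}. For integral fully online matching, the best published ratios are $0.569$ on bipartite graphs~\cite{HTWZ} and $0.539$ on general graphs~\cite{DY}. Ashlagi et al.~\cite{ABD} studied an edge-weighted variant in which vertices leave in their order of arrival.

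Our proofs borrow several ideas. Covering each edge by the gains of its endpoints is the online primal dual method~\cite{DJK}, and the two cases according to the order of arrival appear in~\cite{HTWZ,TZ}. Kesselheim et al.~\cite{KMPS} design online algorithms through the minimax theorem and posterior martingales. We apply martingale arguments to the dual of the best online algorithm. Assadi, Jiang, and Xiang~\cite{AJX} label vertices by random walks, reflect the walks across an edge, and spread out their starting times, in their hardness result for preemptive and streaming matching. Our instances use these three ingredients. They additionally give each vertex its own adapted sign function, which lets matched trajectories deviate from exact reflection. The process inside $S_g$ is a martingale of Az\'ema and Yor~\cite{AY}, and Lemma~\ref{lem:law} is a case of Lehoczky's drawdown formula~\cite{Leh}.

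\section{Preliminaries}

\paragraph{Model.}
An instance is a finite sequence of events, with one arrival and one later deadline for each vertex. A vertex is \emph{present} from its arrival through its deadline. An arrival reveals the edges between the new vertex and the present vertices, and there are no other edges. Deadlines are not announced in advance. The algorithm may increase $x_{uv}$ while both endpoints of edge $(u,v)$ are present, subject to $x_u=\sum_v x_{uv}\le1$ for all $u$. Let $\ALG=\sum_{(u,v)}x_{uv}$, and let $\OPT$ be the size of a maximum matching. The algorithm is $\Gamma$-competitive if $\E[\ALG]\ge\Gamma\cdot\OPT$ on every instance.

\paragraph{Minimax Framework.}
Name the vertices by their order of arrival. A \emph{lazy} algorithm is deterministic and matches each edge only at the earlier deadline of its endpoints. It is a vector with one entry $x_{uv}\in[0,1]$ for each event sequence ending in a deadline, say of $u$, and each present neighbor $v$ of $u$. The lazy algorithms form a convex set that is compact in the product topology. A lazy algorithm specified on the prefixes of some instances extends to all instances by setting the other entries to zero.

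\begin{lemma}\label{lem:minimax}
Suppose that for every finitely supported distribution over instances, some lazy algorithm has $\E[\ALG]\ge\Gamma\cdot\E[\OPT]$. Then some lazy algorithm is $\Gamma$-competitive.
\end{lemma}
\begin{proof}
On a finite set of instances, the lazy algorithms form a polytope on which $\ALG$ is linear. By the minimax theorem, one of them has $\ALG\ge\Gamma\cdot\OPT$ on the whole set. Each instance imposes a closed condition, so by compactness some lazy algorithm satisfies all of them.
\end{proof}

\paragraph{Brownian Motion.}
We have $\Pr_\tau[M\ge m]=\min\{1,\tau/m\}$ for $0<m\le1$. Thus $M$ has density $\tau/m^2$ on $(\tau,1)$ and an atom of mass $\tau$ at $1$.

Let $g$ be any convex, nondecreasing, Lipschitz function with $g(0)=0$, and let $g'\ge0$ be a bounded choice of subgradients. Write
\[
\ell_g(b,x)=g(b)+g'(b)(x-b)
\]
for its tangent at $b$. This is nondecreasing in $x$, and nondecreasing in $b$ for $b\le x$. Therefore, if $B_0=\tau$, then
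\begin{equation}\label{eq:S-range}
g(\tau)\le S_g\le\ell_g(\tau,M).
\end{equation}
We use two classical facts. First, $\ell_g(L_t,B_t)$ is a bounded continuous martingale~\cite{AY,CEO}. Second, a continuous martingale in $[0,1]$ that starts at $\tau$ and ends in $\{0,1\}$ is a time change of $B$, by the Dambis--Dubins--Schwarz theorem~\cite[Chapter V]{RY}. Neither $M$ nor $S_g$ is affected by such a time change.

For $c>0$ and $0<m\le1$, define $p_g(\tau;c,m)=0$ if $g(\tau)\ge c$, and otherwise
\begin{equation}\label{eq:p}
p_g(\tau;c,m)=\min_{0\le b\le\tau}\ \Big(1-\frac bm\Big)^+\cdot\frac{c-g(\tau)}{c-g(b)} .
\end{equation}

\begin{lemma}\label{lem:law}
If $c\ne g(\tau)$, then $\Pr_\tau[S_g\le c,\ M<m]=p_g(\tau;c,m)$. As a function of $\tau$, $p_g$ is continuous on $[0,1]$ and concave on $I=\{\tau: g(\tau)<c,\ \tau<m\}$.
\end{lemma}
\begin{proof}
Both sides vanish if $g(\tau)>c$ or $\tau\ge m$, so let $\tau\in I$. Let $b^*=\inf\{b\in I:\ell_g(b,m)>c\}$, with $b^*=\sup I$ if this set is empty. The derivative of $(m-b)/(c-g(b))$ has the sign of $\ell_g(b,m)-c$. Hence the minimum in Eqn.~\eqref{eq:p} is attained at $\min\{\tau,b^*\}$.

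If $\tau\le b^*$, then $M<m$ implies $S_g\le c$ almost surely, and the probability is $1-\tau/m$. If $\tau>b^*$, stop when $B_t$ reaches $b^*$ or $\ell_g(L_t,B_t)$ exceeds $c$. This happens before $B_t$ reaches $m$. The stopped martingale equals $g(b^*)$ in the first case and $c$ in the second. So the first case has probability $(c-g(\tau))/(c-g(b^*))$. Restarting from $b^*$ gives the remaining factor $1-b^*/m$.

The function $p_g$ is continuous on $I$ and tends to $0$ at its right end. It is linear up to $b^*$, and after $b^*$ it is concave and lies below the same line. Hence it is concave on $I$.
\end{proof}

\paragraph{Admissible Functions.}
Let $f$ be admissible. For $0<c<\Gamma$, let $m_c=\inf\{m:f(m)>c\}\le c+\gamma$. Then
\[
h(x)=\E_x[f(M)]=\int_0^\Gamma\min\{1,x/m_c\}\dd c .
\]
So $h$ is concave and nondecreasing, with $h(0)=0$ and $h(1)=\Gamma$. We use the supergradient $h'(x)=(h(x)-f(x))/x$, the right derivative at $x=0$, and $g'(x)=h'(1-x)$. Conditioning on whether $B$ reaches $1-b$ gives
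\begin{equation}\label{eq:tangent}
\forall\, b\le x:\qquad \ell_g(b,x)+\E_{1-x}\big[f(\max\{1-b,M\})\big]=\Gamma .
\end{equation}
In particular, $S_g\le\Gamma$. For $s\in[0,\Gamma]$, Lemma~\ref{lem:law} yields
\begin{equation}\label{eq:C}
C(\tau,s):=\E_\tau\big[\max\{s,f(M),S_g\}\big]=\Gamma-\int_s^\Gamma p_g(\tau;c,m_c)\dd c ,
\end{equation}
which is continuous in each variable. Eqn.~\eqref{eq:main} says that $C(\tau,0)\le\tau$.

We will also need the following parameters:
\[
\delta(b)=\int_{1-b}^1\frac{f(m)-f_0(m)}{m^2}\dd m,\qquad a(b)=\delta(b)-\ln(1-b),\qquad \delta=\delta(\tfrac12),\qquad \kappa=1+\ln\gamma-\delta .
\]
Substituting into Eqn.~\eqref{eq:hg} shows that
\begin{equation}\label{eq:a}
\forall\, b\le\Gamma:\qquad g(b)=b-(1-b)\,a(b)\quad\text{and}\quad g'(b)\le a(b),
\end{equation}
where $g'(b)=a(b)$ if $f(1-b)=f_0(1-b)$. Eqn.~\eqref{eq:a} does not use that $f=f_0$ on $[0,\frac12)$. Finally, $h(\tau)\le(1-\kappa)\tau$, with equality for $\tau\le\gamma$. Hence the inequality
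\begin{equation}\label{eq:X}
X(\tau):=\E_\tau\big[(S_g-f(M))^+\big]\le\kappa\tau
\end{equation}
implies Eqn.~\eqref{eq:main} at $\tau$, and is equivalent to it if $\tau\le\gamma$.

\section{An Optimal Fractional Algorithm}\label{sec:algorithm}

This section proves Theorem~\ref{thm:algorithm}. Fix a feasible $\Gamma$, an admissible $f$ satisfying Eqn.~\eqref{eq:main}, and a finitely supported distribution over instances. The $k$-th event takes place at time $k$. Let $r_v$ and $d_v$ be the random times of the arrival and the deadline of $v$. Sums over $v$ range over the vertices that arrive.

\subsection{Martingale Prices}

\begin{lemma}\label{lem:prices}
The random instance can be realized on a filtered probability space, together with a continuous martingale $P_v(t)\in[0,1]$, $t\ge r_v$, for each vertex $v$, such that:
\begin{itemize}
\item for every edge $(u,v)$, we have $P_u(t)+P_v(t)\ge1$ whenever both endpoints are present;
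\item some lazy algorithm has $\E[\ALG]\ge\E\big[\sum_vP_v(r_v)\big]$.
\end{itemize}
\end{lemma}
\begin{proof}
Maximizing $\E[\ALG]$ over lazy algorithms is a finite linear program, with one capacity constraint for each vertex of each instance in the support. Divide each dual variable by the probability of its instance. The dual then asks for random variables $y_v\ge0$, determined by the instance, that minimize $\E[\sum_vy_v]$ subject to
\[
\E\big[y_u+y_v\mid\mathcal H\big]\ge1
\]
for every history $\mathcal H$ ending in a deadline, say of $u$, and every present neighbor $v$ of $u$. Fix an optimal dual solution. By strong duality, some lazy algorithm has $\E[\ALG]=\E[\sum_vy_v]$.

Let $(\mathcal F_t)$ be the filtration of an auxiliary Brownian motion. Generate the $k$-th event, with its correct conditional distribution given the earlier events, from the increment of this motion over $[k-1,k]$. Conditioning the instance on $\mathcal F_k$ is then the same as conditioning it on its first $k$ events. Every martingale in a Brownian filtration has a continuous version~\cite[Chapter V]{RY}, so we may take $Q_v(t)=\E[y_v\mid\mathcal F_t]$ to be continuous.

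An edge $(u,v)$ is known from time $\max\{r_u,r_v\}$ on, and $Q_u+Q_v\ge1$ holds almost surely at the stopping time $\min\{d_u,d_v\}$. Taking conditional expectations shows that it holds at all times in between. Finally, let $P_v$ agree with $Q_v$ until the first time $t\ge r_v$ with $Q_v(t)\ge1$, and let it equal $1$ from then on. This is a continuous martingale with $P_v(r_v)\le Q_v(r_v)$, and the edge inequalities still hold.
\end{proof}

\subsection{Gains from Price Trajectories}

A vertex that arrives at price $\tau$ may receive a gain of $\tau$ in expectation. If Eqn.~\eqref{eq:main} has slack at $\tau$, we spend the slack on a guaranteed minimum gain. Define the \emph{reserve}
\[
s(\tau)=\max\big\{s\in[0,\Gamma]:C(\tau,s)\le\tau\big\}.
\]

\begin{lemma}\label{lem:reserve}
For all $b\le\tau$, we have $C(b,s(\tau))\ge\min\{b,\Gamma\}$.
\end{lemma}
\begin{proof}
We first show that, for $s<\Gamma$, $C(b,s)\le b$ implies $C(\tau,s)\le\tau$. Let
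\[
t_0=\sup\{t:g(t)\le s,\ f(t)\le s\}<1 .
\]
For $t>t_0$, Eqn.~\eqref{eq:S-range} and $M\ge t$ give $C(t,s)=C(t,0)\le t$. By continuity, $C(t_0,s)\le t_0$. For every $c\in(s,\Gamma)$, the set $I$ of Lemma~\ref{lem:law} with $m=m_c$ contains $[0,t_0)$. So $C(\cdot,s)$ is convex on $[0,t_0]$ by Eqn.~\eqref{eq:C}. If $\tau<t_0$, the inequalities at $b$ and at $t_0$ therefore give the one at $\tau$.

If $s(\tau)=\Gamma$, then $C(b,s(\tau))=\Gamma$. Otherwise every $s\in(s(\tau),\Gamma)$ has $C(\tau,s)>\tau$, and hence $C(b,s)>b$. Let $s$ decrease to $s(\tau)$.
\end{proof}

\begin{definition}[Gain]
Take the trajectory of $P_v$ on $[r_v,d_v]$, and extend it by an independent Brownian motion until it reaches $0$ or $1$. The \emph{gain} $\alpha_v$ is the expectation, over the extension only, of $\max\{s(P_v(r_v)),f(M),S_g\}$ evaluated on the extended trajectory.
\end{definition}

Given $\mathcal F_{r_v}$, the extended trajectory is a time-changed Brownian motion from $\tau=P_v(r_v)$. Hence
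\begin{equation}\label{eq:budget}
\E[\alpha_v\mid\mathcal F_{r_v}]=C(\tau,s(\tau))\le P_v(r_v).
\end{equation}

\subsection{Analysis of the Algorithm}

\begin{lemma}[Approximate Dual Feasibility]\label{lem:cover}
Almost surely, $\alpha_u+\alpha_v\ge\Gamma$ for every edge $(u,v)$.
\end{lemma}
\begin{proof}
Let $u$ be the endpoint with the earlier deadline.

\medskip\noindent\textbf{Case 1: $u$ arrives before $v$.}
Let $b$ be the minimum of $P_v$ on $[r_v,d_u]$, and let $x=P_v(d_u)$. The term $S_g$ gives $\alpha_v\ge\ell_g(b,x)$. By Lemma~\ref{lem:prices}, the maximum of $P_u$ on $[r_u,d_u]$ is at least $1-b$, and $P_u(d_u)\ge1-x$. Since $f$ is nondecreasing and $M$ is stochastically increasing in the starting point,
\[
\alpha_u\ge\E_{1-x}\big[f(\max\{1-b,M\})\big].
\]
The two bounds sum to $\Gamma$ by Eqn.~\eqref{eq:tangent}.

\medskip\noindent\textbf{Case 2: $v$ arrives before $u$.}
Let $b$ be the minimum of $P_u$ on $[r_u,d_u]$. Vertex $v$ is present throughout this interval, so its price reaches at least $1-b$. Thus $\alpha_v\ge f(1-b)\ge(\Gamma-b)^+$.

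Now consider the extension of $P_u$. If it reaches $1$ before $b$, then $f(M)=\Gamma$. Otherwise it restarts from $b$ with running minimum $b$, and the conditional expected gain is at least $C(b,s(P_u(r_u)))$. By Lemma~\ref{lem:reserve}, $\alpha_u\ge\min\{b,\Gamma\}$. Again the two bounds sum to $\Gamma$.
\end{proof}

The proof of the next lemma is in Appendix~\ref{sec:lower}.

\begin{lemma}\label{lem:605}
The ratio $0.605$ is feasible.
\end{lemma}

\begin{theorem}[Theorem~\ref{thm:algorithm} Restated]
Some lazy algorithm is $\Gamma^*$-competitive on general graphs, and $\Gamma^*\ge0.605$.
\end{theorem}
\begin{proof}
Consider the best lazy algorithm for a finitely supported distribution. For every feasible $\Gamma$, Lemma~\ref{lem:prices}, Eqn.~\eqref{eq:budget}, and Lemma~\ref{lem:cover} give
\[
\E[\ALG]\ge\E\Big[\sum_vP_v(r_v)\Big]\ge\E\Big[\sum_v\alpha_v\Big]\ge\Gamma\cdot\E[\OPT],
\]
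where the last step also uses $\alpha_v\ge0$. Take the supremum over $\Gamma$ and apply Lemma~\ref{lem:minimax}. The numerical bound is Lemma~\ref{lem:605}.
\end{proof}

\section{A Matching Hardness Result}\label{sec:hardness}

This section proves Theorem~\ref{thm:hardness}. Throughout, suppose that some randomized algorithm is $\Gamma$-competitive on bipartite graphs, where $\Gamma\in[\frac12,1)$. We derive gains on discrete trajectories, pass to a limit, and turn the limit into an admissible function.

\subsection{Hard Instances from Random Walks}

Fix a positive integer $N$. A \emph{walk} is a finite sequence $\pi=(\pi_0,\dots,\pi_k)$ in $\{0,\frac1N,\dots,1\}$ with increments $\pm\frac1N$, in which only the last entry may be $0$ or $1$. We allow $k=0$. If $0<\pi_k<1$, let $\pi^+$ and $\pi^-$ be its two one-step extensions.

\begin{definition}[Compatible Walks]
Two walks are \emph{compatible} if they can be placed on intersecting intervals of integer times so that, at every common time, their entries sum to at least $1+\frac2N$.
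\end{definition}

Fix also a positive integer $K$. A \emph{type} $\theta$ consists of a starting point $\tau_\theta$ and a deterministic stopping rule for the simple random walk. The rule must stop at $0$ and $1$, and after at most $K$ steps. Let $\Pr_\theta[\pi]$ be the probability that the stopped walk is $\pi$.

\begin{lemma}\label{lem:instance}
Let $\lambda_\theta\ge0$ be weights on types, and let $w(\pi,\pi')\ge0$ be weights on ordered pairs of compatible walks with at most $K$ steps. Suppose that for every such walk $\pi$,
\begin{equation}\label{eq:load}
\sum_{\pi'}\big(w(\pi,\pi')+w(\pi',\pi)\big)\le\sum_\theta\lambda_\theta\Pr\nolimits_\theta[\pi].
\end{equation}
Then $\Gamma\sum_{\pi,\pi'}w(\pi,\pi')\le\sum_\theta\lambda_\theta\tau_\theta$.
\end{lemma}
\begin{proof}
The weights range over a rational polyhedral cone, so we may assume they are integers. Let $T>K$, and toss independent fair coins $\omega_1,\dots,\omega_{T+K}\in\{\pm1\}$. A \emph{sign function} $\sigma$ maps every sequence of fewer than $T+K$ coins to $\{\pm1\}$. Let $Z$ be the number of sign functions.

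\medskip\noindent\textbf{The instance.}
For each of the two sides, each $r\in\{0,\dots,T-1\}$, each type $\theta$, and each sign function $\sigma$, create $\lambda_\theta$ vertices that arrive in round $r$. Such a vertex $v$ has prices
\[
P_v(r)=\tau_\theta,\qquad P_v(t+1)=P_v(t)+\tfrac1N\,\sigma(\omega_1,\dots,\omega_t)\,\omega_{t+1}.
\]
Its deadline is in the round in which $\theta$ stops this walk. Round $t$ first updates the prices using $\omega_t$ (if $t\ge1$), then has all its arrivals, and then has all its deadlines. An arriving vertex $v$ is joined to a present vertex $u$ of the other side if and only if, \emph{for every outcome of the future coins}, $P_u+P_v\ge1$ in all rounds in which both are present. Thus the events of round $t$ depend only on $\omega_1,\dots,\omega_t$.

\medskip\noindent\textbf{The algorithm.}
Consider the current matching size plus $\sum_v(1-x_v)P_v$, summed over the present vertices. An arrival increases this quantity by $\tau_\theta$. A price update leaves its expectation unchanged. Neither matching an edge nor a deadline increases it. Therefore
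\[
\E[\ALG]\le2TZ\sum_\theta\lambda_\theta\tau_\theta .
\]

\noindent\textbf{The optimum.}
Fix the coins $\omega$. Split each sign function into its $T+K$ values on the prefixes of $\omega$ and its restriction $\zeta$ to all other sequences. Group the vertices into classes by side, arrival round $r$, realized walk $\pi$, and $\zeta$. As the values on the prefixes vary, every sequence of increments occurs equally often. So each class has $2^{T+K}\sum_\theta\lambda_\theta\Pr_\theta[\pi]$ vertices.

For each compatible pair $(\pi,\pi')$, fix a placement as in the definition, in which $\pi'$ starts $d$ steps after $\pi$. Here $|d|\le K$. We claim that the classes $(r,\pi,\zeta)$ and $(r+d,\pi',-\zeta)$ on opposite sides are completely joined. Take one vertex from each class, and any outcome of the coins after the later arrival. While both vertices are present and this outcome agrees with $\omega$, their prices sum to at least $1+\frac2N$. The first coin that differs from $\omega$ lowers the sum by at most $\frac2N$. Afterwards the two vertices use opposite signs, so the sum stays constant. This proves the claim.

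Spread a mass of $2^{T+K}w(\pi,\pi')$ uniformly over the edges between any two such classes. By Eqn.~\eqref{eq:load}, the result is a fractional matching. For each $(\pi,\pi')$ there are two choices of side, at least $T-K$ choices of $r$, and $Z/2^{T+K}$ choices of $\zeta$. As the graph is bipartite,
\[
\OPT\ge2(T-K)Z\sum_{\pi,\pi'}w(\pi,\pi').
\]
Use $\E[\ALG]\ge\Gamma\cdot\E[\OPT]$ and let $T\to\infty$.
\end{proof}

\begin{lemma}\label{lem:discrete}
There is a function $\alpha$ from all walks to $[0,\Gamma]$ such that:
\begin{enumerate}
\item $\alpha(\pi)+\alpha(\pi')\ge\Gamma$ whenever $\pi$ and $\pi'$ are compatible;
\item $\alpha((\tau))\le\tau$ for every one-entry walk $(\tau)$;
\item $\alpha(\pi)\ge\frac12\big(\alpha(\pi^+)+\alpha(\pi^-)\big)$ whenever $\pi$ can be extended;
\item $\alpha(\pi)\ge f_0(\max\pi)-\frac2N$ for every $\pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:instance} and Farkas' lemma, there is a function $\alpha_K\ge0$ on walks with at most $K$ steps that satisfies the first statement and has $\sum_\pi\Pr_\theta[\pi]\,\alpha_K(\pi)\le\tau_\theta$ for all types $\theta$. We may truncate it at $\Gamma$. Let $\alpha_\infty$ be a pointwise limit along a subsequence $K\to\infty$. Define $\alpha(\pi)$ as the supremum of the expected final value of $\alpha_\infty$, over all bounded stopping rules for a simple random walk that continues $\pi$. Then $\alpha\ge\alpha_\infty$, and the first three statements hold.

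The last statement is trivial if $\max\pi<\frac2N$. Otherwise $\pi$ is compatible with the one-entry walk $(1-\max\pi+\frac2N)$, and it follows from the first two statements.
\end{proof}

\subsection{Passing to the Limit}

\begin{lemma}\label{lem:limit}
There is a concave, nondecreasing, Lipschitz function $\tilde h$ on $[0,1]$ with $0\le\tilde h(x)\le x$ and $\tilde h(1)=\Gamma$ that has the following properties, where $\tilde g(x)=\Gamma-\tilde h(1-x)$. For $0<x<x'\le1$,
\begin{equation}\label{eq:limit1}
\frac{\tilde h(x)}{x}\ge\frac{\tilde h(x')}{x'}+\int_x^{x'}\frac{f_0(m)}{m^2}\dd m .
\end{equation}
For $0<\tau\le\mu<1$ with $\mu>\gamma$,
\begin{equation}\label{eq:limit2}
\tau\ge\frac\tau\mu\,\tilde h(\mu)+\int_0^{\mu-\gamma}\Big(1-\frac\tau\mu-p_{\tilde g}(\tau;c,c+\gamma)\Big)\dd c .
\end{equation}
\end{lemma}
\begin{proof}
Let $N$ range over the powers of two. Let $h_N(x)$ be the infimum of $\alpha(\pi)$ over the walks that end at $x$, and interpolate linearly. By Lemma~\ref{lem:discrete}, $h_N$ is concave, $0\le h_N(x)\le\min\{x,\Gamma\}$, and $h_N(1)\ge\Gamma-\frac2N$. Its slopes thus lie in $[-2,1]$. Pass to a subsequence that converges uniformly, and let $\tilde h$ be the limit. It is concave and attains its maximum $\Gamma$ at $1$, so it is nondecreasing. By continuity, it suffices to prove the two inequalities for dyadic $x,x',\tau,\mu$. Note that $\alpha$ is a bounded supermartingale along a simple random walk.

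\medskip\noindent\textbf{Proof of Eqn.~\eqref{eq:limit1}.}
Take any walk that ends at $x$, and continue it at random until it reaches $0$ or $x'$. With probability $x/x'$ it reaches $x'$, and its gain is then at least $h_N(x')$. Otherwise its gain is at least $f_0(m)-\frac2N$, where $m$ is the maximum of the continuation. In the limit $m$ has density $x/m^2$ on $(x,x')$. Optional stopping gives the inequality.

\medskip\noindent\textbf{Proof of Eqn.~\eqref{eq:limit2}.}
Let $\pi$ be a simple random walk from $\tau$, run until it reaches $0$ or $1$. Let $q_N(c)$ be the probability that it ends at $0$ with $\alpha(\pi)\le c$. Optional stopping at the first visit to $0$ or $\mu$ gives
\[
\tau\ge\frac\tau\mu\,h_N(\mu)+\int_0^{\mu-\gamma}\Big(1-\frac\tau\mu-q_N(c)\Big)\dd c .
\]
By Fatou's lemma, it remains to show that $\limsup_Nq_N(c)\le p_{\tilde g}(\tau;c,m)$ for $m=c+\gamma$, whenever $0<c<\mu-\gamma$ and $c\ne\tilde g(\tau)$.

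Fix a dyadic $b\in(0,\tau]$, and let $N$ be large. Choose a walk $\rho^0$ that ends at $1-\tau+\frac4N$ and has $\alpha(\rho^0)\le h_N(1-\tau+\frac4N)+\frac1N$. Let $t_b$ be the first time at which $\pi$ equals $b$ or exceeds $m+\frac2N$. For $t\le t_b$, let $\rho^t$ be $\rho^0$ followed by the reflected entries $1-\pi_i+\frac4N$, $1\le i\le t$. Then $Y_t=\Gamma-\alpha(\rho^t)$ is a submartingale, and it has the following properties.
\begin{itemize}
\item We have $Y_0=\tilde g(\tau)+o(1)$. If $\pi_t=b$, then $Y_t\le\tilde g(b)+o(1)$ by the definition of $h_N$.
\item We have $\alpha(\pi)\ge Y_0$. For $t<t_b$, $\alpha(\pi)$ is at least \emph{both} possible values of $Y_{t+1}$ given $\pi_0,\dots,\pi_t$. Indeed, align the last entry of $\rho^0$ with $\pi_0$. Then $\rho^0$ and both extensions of $\rho^t$ are compatible with $\pi$.
\end{itemize}

If $\tilde g(\tau)>c$, then $q_N(c)=0$ for large $N$. Suppose that $\tilde g(\tau)<c$. Stop at time $t_b$, or earlier as soon as one of the two possible next values of $Y$ exceeds $c$. The stopped value of $Y$ is at most $c$. Let $q$ be the probability that we stop with $\pi_t=b$. Optional stopping gives
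\[
\tilde g(\tau)\le q\,\tilde g(b)+(1-q)\,c+o(1),\qquad\text{that is,}\qquad q\le\frac{c-\tilde g(\tau)}{c-\tilde g(b)}+o(1).
\]
If we stop anywhere else, then $\alpha(\pi)>c$, by the second property above or by the last statement of Lemma~\ref{lem:discrete}. If we stop at $b$, then by that same statement the event defining $q_N(c)$ requires $\pi$ to go from $b$ to $0$ without exceeding $m+\frac2N$. This has probability $(1-b/m)^++o(1)$. Multiply the two bounds and minimize over $b$ to obtain Eqn.~\eqref{eq:p}.
\end{proof}

\subsection{Constructing an Admissible Function}

Eqn.~\eqref{eq:limit2} will give Eqn.~\eqref{eq:main} for small $\tau$. For large $\tau$ we use a direct estimate.

\begin{lemma}\label{lem:tail}
Let $f$ be admissible with $\kappa>0$, and let $b\in[\gamma/\sqrt2,\frac12]$. Suppose that $f=f_0$ on $[0,1-b)$ and
\begin{equation}\label{eq:tail}
\big(g(b)-b+\gamma\big)^2\le2\kappa b^2\big(1-a(b)\big).
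\end{equation}
Then Eqn.~\eqref{eq:main} holds for all $\tau>b$.
\end{lemma}
\begin{proof}
The function $\Delta(\tau)=g(\tau)-\tau+\gamma=1-\tau-h(1-\tau)$ is convex and nonnegative, and $g'\le1-\kappa$. By Eqn.~\eqref{eq:S-range},
\[
S_g-f(M)\le\Delta(\tau)-(1-g'(\tau))(M-\tau).
\]
The event $M=1$ contributes nothing to $X(\tau)$, and the density of $M$ is at most $1/\tau$. Hence
\[
X(\tau)\le\frac1{2\tau}\cdot\frac{\Delta(\tau)^2}{1-g'(\tau)} .
\]
By Eqn.~\eqref{eq:X}, it suffices to bound the last fraction by $2\kappa b^2$. For $\tau\ge\Gamma$, it equals $\kappa(1-\tau)^2\le\kappa\gamma^2\le2\kappa b^2$. For $b<\tau\le\Gamma$, it equals $\Delta(\tau)^2/(1-a(\tau))$, where $1-a(\tau)=1-\delta+\ln(1-\tau)$ is positive and concave. This function is convex on $[b,\Gamma]$, and it satisfies the bound at both ends.
\end{proof}

\begin{lemma}\label{lem:converse}
If $0.605\le\Gamma\le0.607$ and some randomized algorithm is $\Gamma$-competitive on bipartite graphs, then $\Gamma$ is feasible.
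\end{lemma}
\begin{proof}
Take $\tilde h$ from Lemma~\ref{lem:limit}. Let $\tilde f(x)=\tilde h(x)-x\tilde h'(x)$, using right derivatives, and let $\tilde f(1)=\Gamma$. This function is nondecreasing and at most $\Gamma$, and $\tilde f\ge f_0$ by Eqn.~\eqref{eq:limit1}. Since the derivative of $\tilde h(x)/x$ is $-\tilde f(x)/x^2$, the functions $\tilde f,\tilde h,\tilde g$ are related by Eqn.~\eqref{eq:hg}.

By Eqn.~\eqref{eq:a}, the continuous function $\tilde a(b)=(b-\tilde g(b))/(1-b)$ is at least $-\ln(1-b)$. So $b(2-\tilde a(b))$ is less than $0.6$ at $b=0.4$. At $b=\frac12$ it equals $\Gamma+\frac12-\tilde h(\frac12)\ge\Gamma$. Choose $b\in(0.4,0.5]$ with
\begin{equation}\label{eq:b}
b\,(2-\tilde a(b))=\Gamma ,
\end{equation}
and let $\mu=1-b$. Define $f=f_0$ on $[0,\mu)$ and $f=\tilde f$ on $[\mu,1]$. Then $f$ is admissible, $h=\tilde h$ on $[\mu,1]$, $g=\tilde g$ on $[0,b]$, and $a(b)=\tilde a(b)<1$. We verify Eqn.~\eqref{eq:main}, which is trivial at $\tau=0$.

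\medskip\noindent\textbf{Case 1: $0<\tau\le b$.}
For $m\ge\mu$, we have
\[
\ell_g(\tau,m)\le g(b)+a(b)(m-b)\le m-\gamma .
\]
The second inequality holds because $a(b)<1$, and because it is an equality at $m=\mu$ by Eqns.~\eqref{eq:a} and~\eqref{eq:b}. Now apply Eqn.~\eqref{eq:S-range}. On the event $M\ge\mu$ we have $S_g\le f(M)$, so this event contributes $\frac\tau\mu h(\mu)$ to $C(\tau,0)$. On the event $M<\mu$, both $S_g$ and $f(M)=f_0(M)$ are at most $\mu-\gamma$. By Lemma~\ref{lem:law}, this event contributes exactly the integral in Eqn.~\eqref{eq:limit2}. Hence $C(\tau,0)\le\tau$.

\medskip\noindent\textbf{Case 2: $\tau>b$.}
We first bound $\kappa$. Case 1 and Eqn.~\eqref{eq:X} give $0\le X(0.36)\le0.36\kappa$. So $\delta\le1+\ln0.395<0.0712$, and Eqn.~\eqref{eq:a} gives $g(0.36)\ge0.0288$. As $S_g\ge g(0.36)$ and $\gamma\ge0.393$,
\[
0.36\kappa\ge X(0.36)\ge\int_0^{0.0288}\Big(1-\frac{0.36}{c+0.393}\Big)\dd c>0.0033 .
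\]
Thus $\kappa>0.009$.

It remains to check Eqn.~\eqref{eq:tail}. Let $z=\frac1b-2\in[0,\frac12)$ and $\eta=1-a(b)$. By Eqn.~\eqref{eq:b}, we have $\eta=\Gamma(2+z)-1\le0.214+0.607z$ and $g(b)-b+\gamma=\eta zb$. So Eqn.~\eqref{eq:tail} reads $\eta z^2/2\le\kappa$. If $z\le0.22$, then $\eta z^2/2<0.0085<\kappa$. Otherwise, use $\delta=a(b)+\ln(1-b)$ and $-\ln(1-y)\le y/\sqrt{1-y}$ to get
\[
\kappa=\eta+\ln\Big(1-\frac\eta{1+z}\Big)\ge\eta-\frac{\eta}{\sqrt{(1+z)(1+z-\eta)}} .
\]
Since $1+z-\eta\ge0.393(2+z)$, it suffices that
\[
0.393\,(1-z^2/2)^2(1+z)(2+z)\ge1 .
\]
The left-hand side is log-concave on $[0.22,0.5]$ and exceeds $1.01$ at both ends. Lemma~\ref{lem:tail} completes the proof.
\end{proof}

The proof of the next lemma is in Appendix~\ref{sec:upper}.

\begin{lemma}\label{lem:607}
The ratio $0.607$ is not feasible.
\end{lemma}

\begin{theorem}[Theorem~\ref{thm:hardness} Restated]
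No randomized algorithm is better than $\Gamma^*$-competitive on bipartite graphs, and $\Gamma^*<0.607$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:converse} and~\ref{lem:607}, no algorithm is $0.607$-competitive on bipartite graphs. Theorem~\ref{thm:algorithm} then gives $\Gamma^*<0.607$. If an algorithm were $\Gamma$-competitive on bipartite graphs for some $\Gamma>\Gamma^*$, we would have $0.605<\Gamma<0.607$. Lemma~\ref{lem:converse} would make $\Gamma$ feasible, contrary to the definition of $\Gamma^*$.
\end{proof}

\section{Future Directions}

\paragraph{An Efficient Optimal Algorithm.}
The gains in Section~\ref{sec:algorithm} are local to each vertex, but the prices come from a linear program over all instances. It remains open whether a polynomial-time algorithm, ideally a pricing rule in the style of Eager Water-filling, attains $\Gamma^*$.

\paragraph{Integral vs.\ Fractional Algorithms.}
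Theorem~\ref{thm:hardness} is the strongest upper bound for integral algorithms that can be proved through the fractional relaxation. We do not know whether a randomized integral algorithm attains $\Gamma^*$, even on bipartite graphs.

\newpage
\appendix

\section{Numerical Bounds on the Optimal Ratio}\label{sec:numerics}

Both bounds use a closed form for $X(\tau)$ when $\tau\le\gamma$. By Lemma~\ref{lem:law},
\begin{equation}\label{eq:X-int}
X(\tau)=\int_0^\Gamma\Big(1-\frac\tau{m_c}-p_g(\tau;c,m_c)\Big)\dd c .
\end{equation}
For $g'(\tau)<1$, the equation $\ell_g(\tau,c+\gamma)=c$ has the solution
\[
c(\tau)=\frac{g(\tau)+g'(\tau)(\gamma-\tau)}{1-g'(\tau)},
\]
which is nondecreasing in $\tau$. By Eqn.~\eqref{eq:S-range}, $S_g>f(M)$ forces $S_g\le c(\tau)$. So the integrand in Eqn.~\eqref{eq:X-int} vanishes for $c>c(\tau)$. Wherever we evaluate it below, $m_c=c+\gamma$ for $c\le c(\tau)$. For $g(\tau)<c<c(\tau)$, the minimum in Eqn.~\eqref{eq:p} is attained at the point $b$ where $c(\cdot)$ crosses the level $c$. With this $b$, which does not depend on $\tau$, let
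\[
\psi(c)=\frac{1-b/(c+\gamma)}{c-g(b)}=\frac{A}{c-g(b)}+\frac{1-A}{c+\gamma},\qquad A=1-\frac b{\gamma+g(b)} .
\]
The function $\psi$ is continuous and decreasing, and $\psi(c)=1/(g'(b)(c+\gamma))$ if $c=c(b)$. We obtain
\begin{equation}\label{eq:X-closed}
X(\tau)=c(\tau)-\tau\ln\Big(1+\frac{c(\tau)}\gamma\Big)-\int_{g(\tau)}^{c(\tau)}(c-g(\tau))\,\psi(c)\dd c .
\end{equation}
Let $J(\tau)=\int_{g(\tau)}^{c(\tau)}\psi(c)\dd c$. Where $g$ is positive and smooth, differentiation gives
\begin{equation}\label{eq:X-der}
X'(\tau)=g'(\tau)J(\tau)-\ln\Big(1+\frac{c(\tau)}\gamma\Big),\qquad X''(\tau)=g''(\tau)J(\tau)-g'(\tau)^2\,\psi(g(\tau)),
\end{equation}
because the terms involving $c'(\tau)$ cancel.

Consider a range $[c_1,c_2]$ on which $b$ is a fixed breakpoint of $g$. With $U=\ln\frac{c_2-g(b)}{c_1-g(b)}$ and $W=\ln\frac{c_2+\gamma}{c_1+\gamma}$, we have
\begin{align*}
\int_{c_1}^{c_2}\psi(c)\dd c&=AU+(1-A)W,\\
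\int_{c_1}^{c_2}(c-g(\tau))\,\psi(c)\dd c&=c_2-c_1-A\big(g(\tau)-g(b)\big)U-(1-A)\big(\gamma+g(\tau)\big)W .
\end{align*}
Approximate values below are correct to within one unit in the last digit shown.

\subsection{Proof of Lemma~\ref{lem:605}}\label{sec:lower}

Let $\Gamma=0.605$ and $\gamma=0.395$. Consider the admissible function
\[
f(x)=\begin{cases}
(x-0.395)^+ & x<0.724,\\
0.476 & 0.724\le x<0.82,\\
0.5498 & 0.82\le x<0.92,\\
0.605 & x\ge0.92 .
\end{cases}
\]
Then $g=0$ on $[0,0.08]$. It has slope $0.06$ on $[0.08,0.18]$ and slope $0.15$ on $[0.18,0.276]$, so $g(0.18)=0.006$ and $g(0.276)=0.0204$. On $(0.276,\Gamma]$ we have $g'(\tau)=\delta-\ln(1-\tau)$. Here $\delta\approx0.030075$ and $\kappa\approx0.041056$.

At $b=0.39$, the left-hand side of Eqn.~\eqref{eq:tail} is below $0.0057$ and the right-hand side is above $0.0059$. So Lemma~\ref{lem:tail} covers $\tau>0.39$. By Eqn.~\eqref{eq:X}, it remains to prove $X(\tau)\le0.041\tau$ for $\tau\le0.39$. On $[0,0.08]$ we have $X=0$. For each of the other three pieces we evaluate Eqns.~\eqref{eq:X-closed} and~\eqref{eq:X-der} at one point, using the following ranges.
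\[
\begin{array}{c|c|c|c|c}
\tau & b & [c_1,c_2] & U & W\\\hline
0.13 & 0.08 & [0.003,\ 0.020106] & 1.90243 & 0.042083\\\hline
0.22 & 0.08 & [0.012,\ 0.020106] & 0.51613 & 0.019722\\
 & 0.18 & [0.020106,\ 0.045] & 1.01693 & 0.058240\\\hline
0.31 & 0.18 & [0.033215,\ 0.045] & 0.35981 & 0.027151\\
 & 0.276 & [0.045,\ 0.096469] & 1.12889 & 0.110624
\end{array}
\]

\paragraph{The Linear Pieces.}
By Eqn.~\eqref{eq:X-der}, $X$ is concave on $[0.08,0.18]$ and on $[0.18,0.276]$. We find
\[
X(0.13)\approx0.004489,\quad X'(0.13)\approx0.04189,\qquad X(0.22)\approx0.008832,\quad X'(0.22)\approx0.04244 .
\]
Each of the two tangents lies below $0.041\tau$ on its piece.

\paragraph{The Curved Piece.}
At $\tau=0.31$, the levels $c\le0.096469$ contribute approximately $0.012420$ to Eqn.~\eqref{eq:X-int}. The remaining levels go up to $c(0.31)\approx0.112399$. They have $b\in[0.276,0.31]$, where the right derivative of $g$ lies in $[0.353,0.4012]$. For them the integrand equals $(g(\tau)-\ell_g(b,\tau))\,\psi(c)\le0.00082/(0.353\cdot0.491)<0.0048$. They contribute between $0.079$ and $0.091$ to $J(0.31)$. Therefore
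\[
X(0.31)\le0.0125,\qquad 0.047\le X'(0.31)\le0.052 .
\]

On a subinterval $[\tau_1,\tau_2]$ of $[0.276,0.39]$, Eqn.~\eqref{eq:X-der} and monotonicity give
\[
X''\le\frac1{1-\tau_2}\int_{g(\tau_1)}^{c(\tau_2)}\psi(c)\dd c-a(\tau_1)^2\,\psi(g(\tau_2)).
\]
Using $\psi(c)\le1/(0.353(c+\gamma))$ for $c\ge0.096469$, we obtain the following bounds.
\[
\begin{array}{c|c|c}
[\tau_1,\tau_2] & \text{first term} & \text{second term}\\\hline
{[0.276,\ 0.31]} & \le1.63 & \ge2.6\\
{[0.31,\ 0.35]} & \le1.34 & \ge2.0\\
{[0.35,\ 0.39]} & \le1.27 & \ge1.7
\end{array}
\]
So $X''\le-0.4$ on the whole piece. With $t=|\tau-0.31|$, we conclude that
\[
X(\tau)-0.041\tau\le-0.00021+0.011\,t-0.2\,t^2<0 .
\]
This proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:607}}\label{sec:upper}

Let $\Gamma=0.607$ and $\gamma=0.393$, and suppose that an admissible $f$ satisfies Eqn.~\eqref{eq:main}. Let $(b_1,b_2,b_3)=(0.16,0.24,0.305)$ and $g_i=g(b_i)\ge0$. Let $\hat g$ be the piecewise linear interpolation of $g$ at $0,b_1,b_2,b_3$, extended linearly beyond $b_3$. Define
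\[
X_i(g_1,g_2,g_3)=\E_{b_i}\big[(S_{\hat g}-f_0(M))^+\cdot\mathbf 1[M<\tfrac12]\big].
\]
By Lemma~\ref{lem:law}, this equals $\int_0^\infty\big(1-b_i/m-p_{\hat g}(b_i;c,m)\big)\dd c$ with $m=\min\{c+\gamma,\frac12\}$. For $\hat g$, the minimum in Eqn.~\eqref{eq:p} is attained at an interpolation point, because a ratio of linear functions is monotone. Hence $p_g(b_i;c,m)\le p_{\hat g}(b_i;c,m)$. Since $f=f_0$ on $[0,\frac12)$, Eqn.~\eqref{eq:X} gives
\[
\kappa b_i\ge X(b_i)\ge X_i(g_1,g_2,g_3)\ge0 .
\]

On every trajectory, $S_{\hat g}$ is a supremum of linear functions of $(g_1,g_2,g_3)$. So $X_i$ is convex and lies above its tangent plane at $(0.007,0.017,0.034)$. At this point, the values of $c(\cdot)$ on the three pieces of $\hat g$ are approximately $0.017980$, $0.041286$, and $0.077208$. They are below $\frac12-\gamma$, so Eqn.~\eqref{eq:X-closed} computes $X_i$ in a neighborhood of the point. The derivative of $X_i$ in $g_i$ is $J(b_i)$. For $j<i$, its derivative in $g_j$ is $-\int\frac{c-g_i}{c-g_j}\,\psi(c)\dd c$, taken over the levels $c\ge g_i$ with $b=b_j$. The values are as follows.
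\[
\begin{array}{c|c|r|r|r}
i & X_i & \partial X_i/\partial g_1 & \partial X_i/\partial g_2 & \partial X_i/\partial g_3\\\hline
1 & 0.006446 & 0.94337 & 0 & 0\\
2 & 0.009856 & -0.32297 & 0.76130 & 0\\
3 & 0.012317 & -0.01661 & -0.22970 & 0.57308
\end{array}
\]
Round all coefficients of the tangent planes down. Together with $\delta\ge\delta(b_3)$ and Eqn.~\eqref{eq:a}, this gives
\begin{align*}
0.16\,\kappa&\ge0.943\,g_1-0.00016,\\
0.24\,\kappa&\ge0.761\,g_2-0.323\,g_1-0.00083,\\
0.305\,\kappa&\ge0.573\,g_3-0.230\,g_2-0.017\,g_1-0.00315,\\
\delta&\ge0.07499-1.439\,g_3 .
\end{align*}
Add these inequalities with multipliers $0.31$, $0.76$, $2.512$, and $1$. Each $g_i$ gets a nonnegative coefficient, and $\kappa$ gets the coefficient $0.99816$. Hence $\kappa+\delta>0.0663$. But $\kappa+\delta=1+\ln0.393<0.0661$, a contradiction. \qed

\end{document}
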